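\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\scri}{\mathscr I^+}
\newcommand{\fs}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\hp}{\widehat p}

\begin{document}
\title[Stability of Minkowski space for massless Einstein--Boltzmann]{Conformal collision geometry and the stability of Minkowski space for the massless Einstein--Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q20, 35Q76; Secondary: 83C05, 83C30}
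\keywords{Einstein--Boltzmann system, massless particles, near vacuum, stability of Minkowski space, null infinity.}

\begin{abstract}
We prove that Minkowski space is globally nonlinearly stable as a solution of the Einstein--Boltzmann system for massless particles with a hard-ball cross section. No symmetry is assumed, and the data are Kerr outside a ball. The development is future geodesically complete, with a smooth null infinity and a regular timelike infinity. The gas need not be dilute: every flat solution dominated by a travelling J\"uttner distribution is stable under weak coupling to gravity. This yields complete spacetimes generated by compactly supported clouds of arbitrarily large optical depth. The proof combines Friedrich's conformal equations with a covariant Leibniz rule and a weighted bilinear estimate for the collision operator.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
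\tableofcontents

\section{Introduction}

\subsection{A self-gravitating gas and the Cauchy problem}
On a fixed Minkowski background, small solutions of the relativistic Boltzmann equation exist globally and disperse \cite{Gla,Str,HLPZ}. In general relativity the gas also curves spacetime, so that the vacuum state is the pair formed by the Minkowski metric $\eta$ and $f=0$. We study the stability of this pair for massless particles.

Let $\tilde g$ be a Lorentzian metric of signature $(-,+,+,+)$. The distribution $f\geq0$ is a function on the bundle of future null covectors. In an orthonormal frame a momentum is written $(|p|,p)$ with $p\in\R^3\setminus\{0\}$, and $\hp=p/|p|$. The Einstein--Boltzmann system is
\begin{equation}\label{EB}
\operatorname{Ric}(\tilde g)=\kappa\,\tilde T,\qquad
\tilde Xf=|p|\,Q(f,f),\qquad
\tilde T_{ab}=\int_{\R^3}f\,p_ap_b\,\frac{dp}{|p|}.
\end{equation}
Here $\tilde X$ generates the geodesic flow and $0<\kappa\leq1$ is the gravitational coupling. The tensor $\tilde T$ is trace free, so the first equation is Einstein's equation. The collision operator is
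\[
Q(f,h)=\int_{\R^3}\int_{\Sp^2}B\,\big[f(p')h(q')-f(p)h(q)\big]\,d\omega\,dq=Q^+(f,h)-Q^-(f,h).
\]
With $\fs=2(|p||q|-p\cdot q)$, $P=p+q$ and $E=|p|+|q|$, the outgoing momenta are
\[
p'=\frac P2+\frac{\sqrt\fs}2\,\omega+\frac{P\,(P\cdot\omega)}{2(E+\sqrt\fs)},\qquad q'=P-p'.
\]
We take the hard-ball kernel
\begin{equation}\label{kernel}
B=\frac{\fs}{4|p||q|}\,\sigma_0(\theta),\qquad 0\leq\sigma_0\leq C_0,
\end{equation}
where $\theta$ is the scattering angle in the centre-of-momentum frame and $\sigma_0$ is only measurable. In particular, $0\leq B\leq C_0$.

\subsection{Assumptions and the main results}
Initial data consist of a metric $h$ and a symmetric tensor $k$ on $\R^3$, together with a function $f_0(x,p)$ on $T^*\R^3\setminus\{0\}$. Fix $b>0$ and set
\[
[f_0]_N=\sum_{|\alpha|+|\alpha'|\leq N}\sup_{x,p}\,e^{b|p|}|p|^{|\alpha'|}\,|\partial_x^\alpha\partial_p^{\alpha'}f_0|.
\]
Let $\tilde g_{M,a}$ be the Kerr metric in the outgoing Kerr--Schild coordinates \eqref{Kerr}.

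\begin{definition}
A smooth solution $(h,k,f_0)$ of the Einstein constraint equations is \emph{admissible} if the following hold.
\begin{enumerate}
\item $f_0\geq0$, $f_0=0$ for $|x|\geq1$, and $[f_0]_N<\infty$ for every $N$.
\item For $|x|\geq1$, the pair $(h,k)$ is induced on $\{t=0\}$ by $\hat g=\Phi^*\tilde g_{M,a}$. Here $M\geq0$, $|a|\leq1/2$, and $\Phi$ is a diffeomorphism of $\R^4$ equal to the identity outside $\{|t|\leq1,\ |x|\leq3\}$.
\end{enumerate}
The size of the gravitational part of the data is
\[
\mathscr G=M+\|\Phi-\mathrm{id}\|_{C^{15}}+\|h_{ij}-\delta_{ij}\|_{C^{15}(|x|\leq3)}+\|k\|_{C^{15}(|x|\leq3)}.
\]
\end{definition}

The Einstein cylinder $(\cE,g_\cE)$ and the conformal factor $\Omega_0$ of Minkowski space are recalled in Section~\ref{sec:spaces}.

\begin{theorem}\label{thm:main}
There is $\eps_*>0$, depending only on $b$ and $C_0$, with the following property. If admissible data satisfy $\eps:=\mathscr G+[f_0]_{15}\leq\eps_*$, then:
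\begin{enumerate}
\item[(i)] The maximal future development $(\tilde g,f)$ is smooth and future causally geodesically complete, and $f\geq0$.
\item[(ii)] There is a smooth $\Omega>0$ such that $\Omega$ and $g=\Omega^2\tilde g$ extend smoothly to a boundary $\scri\cup\{i^+\}$ on which $\Omega=0$. The hypersurface $\scri$ is null, $d\Omega\neq0$ on it, and every future null geodesic ends on it. Its generators end at the point $i^+$, which is a nondegenerate critical point of $\Omega$.
\item[(iii)] The distribution $f$, the tensor $T=\Omega^{-2}\tilde T$ and the rescaled Weyl tensor $d^a{}_{bcd}=\Omega^{-1}C^a{}_{bcd}$ extend smoothly to this boundary. Apart from a region near spatial infinity where it is exactly Kerr, the development is a subset of $\cE$ on which
\begin{equation}\label{close}
|g-g_\cE|+|\Omega-\Omega_0|+|d|+|T|\leq C\eps.
\end{equation}
\end{enumerate}
\end{theorem}

The second result removes the smallness of the collision frequency. Call a mild solution $\bar f$ of the Boltzmann equation on $\{t\geq0\}$ in Minkowski space \emph{dominated} if its datum $\bar f_0$ satisfies condition (1) above and, for some $A$,
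\begin{equation}\label{dominated}
|\bar f(t,x,p)|\leq A\exp\big(-b\,|p|\,\langle x-t\hp\rangle^2\big).
\end{equation}
Its \emph{optical depth} is $\iint\bar f_0(x_1,0,0,p)\,dp\,dx_1$. Up to a factor given by the total cross section, this is the number of mean free paths across the cloud.

\begin{theorem}\label{thm:large}
Let $\bar f$ be dominated. There is $\eps_*>0$, depending on $\bar f$, $b$ and $C_0$, such that (i)--(iii) hold for all admissible data with
\[
\eps:=\kappa+\mathscr G+[f_0-\bar f_0]_{15}\leq\eps_*.
\]
In \eqref{close}, $T$ is then replaced by $T-\bar T$, where $\bar T$ is the rescaled energy--momentum tensor of $\bar f$, continued across null infinity by Proposition~\ref{prop:flat}.

Moreover, for $b=1/4$ there are dominated solutions of arbitrarily large optical depth for which such data exist whenever $\kappa$ is small enough.
\end{theorem}

\begin{remark}
If $(\tilde g,f)$ solves \eqref{EB} with coupling $\kappa$, then $(\tilde g,\kappa^{-3}f(\cdot,p/\kappa))$ solves it with coupling $1$ and has the same number density. Thus Theorem~\ref{thm:large} is a statement about the physical system, in which a small $\kappa$ means a low temperature. In both theorems, (iii) implies that the Weyl tensor peels. It also implies that the energy density measured by the observers normal to the cylinder's time slices is $O(\Omega^4)$.
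\end{remark}

\begin{remark}
Two restrictions remain. First, the data are exactly Kerr near infinity, and we do not reach general asymptotically flat data. Exteriors of this kind are also assumed in \cite{LR,FJS,JTV}, and they are the ones produced by gluing \cite{Cor,CS,CD}. Explicit data without symmetry are given in Section~\ref{sec:examples}. Second, soft cross sections are not covered. For massless particles their collision frequency is singular at $p=0$, and their conformal weight is in general not smooth at $\scri$.
\end{remark}

\subsection{Relation to the problem on a flat background}
Hu, Liu, Peng and Zhou \cite{HLPZ} construct near-vacuum solutions for massive particles on Minkowski space. They need regularity in only two spatial variables, and they allow soft as well as hard kernels. The kernel \eqref{kernel} is the massless form of their case $\gamma=1$. The two results do not contain one another. We work with smooth data, but the metric is an unknown and the optical depth may be large.

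The link between the two settings is the characteristic weight $\langle x-t\hp\rangle$. For massless particles, $\frac12|p|\langle x-t\hp\rangle^2$ is the energy of the particle on the Einstein cylinder. It is therefore conserved by collisions as well as by free transport.

\subsection{Ideas and strategies}
The framework is Friedrich's conformal method \cite{F86,F91}, which turns a global problem into a stability problem on a bounded time interval. Three further points are needed.

\medskip
\noindent\textit{Collisions near null infinity.}
For the metric $g=\Omega^2\tilde g$, the collision term acquires the factor $\Omega^2$. This factor is smooth across $\scri$ and small near it. Consequently, a flat solution which is controlled up to a late advanced time continues across $\scri$, whatever its size. Applied to a truncated conformal equilibrium, this produces the opaque clouds of Theorem~\ref{thm:large}.

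\medskip
\noindent\textit{Derivatives adapted to the collision operator.}
Collisions create particles of arbitrarily small and arbitrarily large momentum. The bounds on the momentum support used for collisionless matter in \cite{Tay,JTV} are thus unavailable. We differentiate only along horizontal lifts and Lorentz generators, both of which satisfy a Leibniz rule with $Q$. No derivative falls on the kernel, and no negative power of $|p|$ appears. A decreasing exponential weight absorbs the gravitational blueshift.

\medskip
\noindent\textit{Closing the system at the conformal boundary.}
The wave equation for the rescaled Weyl tensor contains two derivatives of $T$. To avoid a loss of derivatives we adjoin the first two derivatives of $f$ to the unknowns, and express the curvature in their equations through the conformal fields. This extends a device of Joudioux, Thaller and Valiente Kroon \cite{JTV}. The constraints of the enlarged system are recovered from local existence for \eqref{EB} and uniqueness, so no subsidiary system has to be computed.

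\subsection{Related works}
The stability of Minkowski space in vacuum goes back to Friedrich \cite{F86} for hyperboloidal data and to Christodoulou and Klainerman \cite{CK} for Cauchy data; see also \cite{LR}. For massless collisionless matter it was proved by Dafermos \cite{Daf} in spherical symmetry, by Taylor \cite{Tay} without symmetry, and in \cite{BFJST} without support assumptions. The massive case is treated in \cite{LT,FJS}. The work closest to ours is \cite{JTV}, which obtains semi-global stability for massless Vlasov matter by the conformal method. Conformal wave equations were developed by Paetz \cite{Pae} in vacuum, and by Carranza, Hursit and Valiente Kroon \cite{CHV} for trace-free matter.

For the Einstein--Boltzmann system, local existence under regularity conditions on the kernel is due to Bancel and Choquet-Bruhat \cite{BCB}. Lee and Rendall \cite{LeeR} discuss those conditions and the advantages of an orthonormal frame. Spatially homogeneous solutions are studied in \cite{LN,LNST}. Strain, Taylor and Velozo Ruiz \cite{STV} prove global stability without symmetry for the massless hard-ball equation on prescribed FLRW backgrounds. Cao and Li \cite{CL} prove stability of vacuum for the relativistic Vlasov--Maxwell--Boltzmann system by vector field methods. We know of no earlier global result for \eqref{EB} in the asymptotically flat setting.

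The bound \eqref{dominated} is an analogue of the travelling Maxwellian barriers of Illner and Shinbrot \cite{IS} and Toscani \cite{Tos}. Equilibria of massless gases associated with conformal Killing fields are classical; see \cite{CeK}.

\subsection{Other notations}
We write $\langle z\rangle=(1+|z|^2)^{1/2}$, and $A\lesssim B$ when $A\leq CB$. Constants may depend on $b$, $C_0$ and $\bar f$. A star denotes a contraction whose precise form is irrelevant. Causal pasts $J^-$ and $I^-$ are taken in the time slab under consideration.

\subsection{Organization of the paper}
Section~\ref{sec:spaces} sets up the compactification and the function spaces. Section~\ref{sec:collision} contains the collision estimates and the analysis of flat solutions. The regular conformal system is derived in Section~\ref{sec:system} and solved in Section~\ref{sec:energy}. The theorems are proved in Section~\ref{sec:global}. The appendix collects the identities that we use.

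\section{Conformal compactification and weighted spaces}\label{sec:spaces}

All estimates take place on a compact slab of the Einstein cylinder. This section fixes the geometry and the norms.

\subsection{The Einstein cylinder}
Let $\cE=\R\times\Sp^3$, with $g_\cE=-d\tau^2+d\psi^2+\sin^2\psi\,g_{\Sp^2}$. The relations $\tau\pm\psi=2\arctan(t\pm|x|)$ identify $\{t\geq0\}$ with $D_0=\{\tau\geq0,\ \tau+\psi<\pi\}$, and
\[
g_\cE=\Omega_0^2\eta,\qquad
\Omega_0=\cos\tau+\cos\psi=2\cos\frac{\tau+\psi}2\cos\frac{\tau-\psi}2.
\]
Since $\partial_\tau=\frac12(1+t^2+|x|^2)\partial_t+t\,x\cdot\nabla_x$, a particle of Minkowskian momentum $p$ has energy
\begin{equation}\label{energy}
\tfrac12|p|\langle x-t\hp\rangle^2
\end{equation}
on the cylinder.

Put $c_0=\partial_\tau$, and let $c_1,c_2,c_3$ be a left-invariant orthonormal frame on $\Sp^3$. Tensors are identified with their components in this frame, and $cW$ denotes the array $(c_\mu W)$. We consider metrics $g$ for which $\partial_\tau$ is timelike and the slices of constant $\tau$ are spacelike. Let $e_0$ be the future unit normal to the slices, and obtain $e_1,e_2,e_3$ from $c_1,c_2,c_3$ by the Gram--Schmidt process. From now on, $p$ denotes the components of a momentum in the frame $e_a$.

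\subsection{Vector fields and norms}
The Lorentz group acts on the null cone with generators
\[
V_{0i}=|p|\partial_{p^i},\qquad V_{ij}=p^i\partial_{p^j}-p^j\partial_{p^i}.
\]
For each generator $V$, the quantities $V\hp$, $|p|^{-1}V|p|$ and $\operatorname{div}_pV$ are smooth functions of $\hp$. The horizontal lift of $e_a$ is $H_a=e_a+\Gamma_a\cdot V$, where the connection coefficients $\Gamma_a$ are smooth functions of $(g,cg)$. The normalized geodesic field is
\[
\cX_g=|p|^{-1}X=H_0+\hp^{\,i}H_i.
\]
Geodesics of $\Sp^3$ have constant components in a left-invariant frame, so $\cX_{g_\cE}=\partial_\tau+\hp^{\,i}c_i$.

Let $Z$ range over $c_1,c_2,c_3$ and the generators $V$, and let $Z^J$ be a product of $|J|$ such fields. Their commutators are constant linear combinations of the $Z$. For $\beta>0$ define
\[
|u|_\beta=\|e^{\beta|p|}u\|_{L^2_p},\qquad
|u|_{\beta,\infty}=\|e^{\beta|p|}u\|_{L^\infty_p},\qquad
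\|u\|_{n,\beta}=\sum_{|J|\leq n}\big\||Z^Ju|_\beta\big\|_{L^2(\Sp^3)}.
\]
A distribution function is called \emph{smooth} if, locally in spacetime and for some $\beta>0$, all its derivatives along the $c_\mu$ and $V$ are continuous in the norm $|\cdot|_\beta$. This notion is unaffected by smooth changes of frame and by conformal rescalings.

Sobolev's inequality gives
\begin{equation}\label{sob}
\sup_{\Sp^3}|u|_\beta\lesssim\|u\|_{2,\beta}.
\end{equation}
For a coefficient $\mathsf a$ on $\Sp^3\times\Sp^2_{\hp}$, let $\|\mathsf a\|_n=\sum_{|J|\leq n}\|\sup_{\hp}|Z^J\mathsf a|\|_{L^2(\Sp^3)}$. Expanding by Leibniz's rule and placing the factor with fewer derivatives in $L^\infty(\Sp^3)$, we obtain, for $|J|\leq n$,
\begin{equation}\label{product}
\|\mathsf au\|_{n,\beta}+\|[Z^J,\mathsf aZ]u\|_{0,\beta}\lesssim
\begin{cases}
\|\mathsf a\|_n\|u\|_{n,\beta},&n\geq4,\\
\|\mathsf a\|_n\|u\|_{n-1,\beta}+\|\mathsf a\|_{n-1}\|u\|_{n,\beta},&n\geq6.
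\end{cases}
\end{equation}

\section{Estimates for the collision operator}\label{sec:collision}

We show that $Q$ behaves like a pointwise product in the spaces above. We then use this to continue flat solutions across null infinity.

\begin{proposition}\label{prop:Q}
For $\beta>0$,
\begin{equation}\label{bilinear}
|Q^\pm(u,w)|_\beta\leq C_\beta|u|_\beta|w|_\beta,\qquad
|Q^\pm(u,w)|_{\beta,\infty}\leq C_\beta|u|_{\beta,\infty}|w|_{\beta,\infty}.
\end{equation}
If $Y$ is one of the fields $c_\mu$, $V$, $H_a$, then
\begin{equation}\label{leibniz}
YQ(u,w)=Q(Yu,w)+Q(u,Yw)-\frac{Y|p|}{|p|}\,Q(u,w).
\end{equation}
Consequently,
\begin{equation}\label{algebra}
\|Q(u,w)\|_{n,\beta}\lesssim
\begin{cases}
\|u\|_{n,\beta}\|w\|_{n,\beta},&n\geq4,\\
\|u\|_{n,\beta}\|w\|_{n-1,\beta}+\|u\|_{n-1,\beta}\|w\|_{n,\beta},&n\geq6.
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
For the loss term, \eqref{bilinear} follows from $|Q^-(u,w)|\leq4\pi C_0|u|\,\|w\|_{L^1_p}$. For the gain term, put $u_\beta=e^{\beta|p|}|u|$ and $w_\beta=e^{\beta|p|}|w|$. Since $|p'|+|q'|=|p|+|q|$,
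\[
e^{\beta|p|}|Q^+(u,w)|\leq\iint B\,e^{-\beta|q|}\,u_\beta(p')\,w_\beta(q')\,d\omega\,dq.
\]
This gives the $L^\infty$ bound. By the Cauchy--Schwarz inequality and $B\leq C_0$, the square of the right-hand side is at most
\[
C_\beta\iint B\,u_\beta(p')^2\,w_\beta(q')^2\,d\omega\,dq.
\]
Integrate in $p$ and exchange incoming and outgoing momenta, which preserves $B\,dp\,dq\,d\omega$. The result is at most $4\pi C_0C_\beta|u|_\beta^2|w|_\beta^2$, and \eqref{bilinear} follows.

The operator $|p|Q$ commutes with Lorentz transformations by \eqref{covariant}. Differentiating along a one-parameter subgroup gives \eqref{leibniz} for $Y=V$. This holds first for smooth $u,w$ with compact support in $p\neq0$, and then in general by density and \eqref{bilinear}. For $Y=c_\mu$ the identity is immediate, because $Q$ has the same form at every point in the orthonormal frame. Each $H_a$ is a combination of these fields with coefficients independent of $p$.

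By \eqref{leibniz}, $Z^JQ(u,w)$ is a sum of terms $Q(Z^{J'}u,Z^{J''}w)$ with $|J'|+|J''|\leq|J|$, multiplied by smooth functions of $\hp$. Apply \eqref{bilinear} pointwise on $\Sp^3$, and \eqref{sob} to the factor with fewer derivatives. This proves \eqref{algebra}.
\end{proof}

Under the rescaling $g=\Omega^2\tilde g$, the Boltzmann equation becomes $\cX_gf=\Omega^2Q(f,f)$; see \eqref{confB}. Only its values for $\Omega\geq0$ have physical meaning. For $0<\delta\leq1/2$, choose a smooth function $\zeta$ such that
\[
\zeta(y)=y^2\quad(y\geq0),\qquad 0\leq\zeta(y)\leq y^2,\qquad\zeta(y)=0\quad(y\leq-\delta).
\]
We shall work with the equation
\begin{equation}\label{Bz}
\cX_gf=\zeta(\Omega)\,Q(f,f)
\end{equation}
on the slab $\mathcal S=[0,\pi+\delta]\times\Sp^3$.

\begin{proposition}[Continuation across null infinity]\label{prop:flat}
Let $A,\beta>0$, and let $\delta$ be small in terms of $A$, $\beta$ and $C_0$. Consider \eqref{Bz} with $(g,\Omega)=(g_\cE,\Omega_0)$ and a datum $u_0$ such that $|u_0|_{\beta,\infty}\leq A$ and every $|Z^Ju_0|_{\beta,\infty}$ is bounded. Suppose that a mild solution exists in $\{\tau+\psi<\pi-\delta\}$ and satisfies $|u|_{\beta,\infty}\leq A$ there. Then it extends to a solution on $\mathcal S$ with $|u|_{\beta,\infty}\leq2A$, and all its derivatives along the $c_\mu$ and $V$ are bounded in $|\cdot|_{\beta,\infty}$.
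\end{proposition}

\begin{proof}
The characteristics preserve $|p|$. By \eqref{bilinear}, Picard iteration gives a local solution on $\Sp^3$, which continues as long as $N(\tau)=\sup_{\Sp^3}|u(\tau)|_{\beta,\infty}$ is finite. Backward characteristics do not leave $\{\tau+\psi<\pi-\delta\}$. By uniqueness, the solution agrees with the given one in that set.

In the rest of $\mathcal S$ we have $\Omega_0\leq\delta$, and hence $\zeta(\Omega_0)\leq\delta^2$. Follow a characteristic backward until it meets $\tau=0$ or $\tau+\psi=\pi-\delta$. This gives
\[
N(\tau)\leq A+2C_\beta\delta^2\int_0^\tau N^2\,d\tau'.
\]
If $32C_\beta\delta^2A<1$, then $N\leq2A$ up to time $\pi+\delta<4$.

The commutator $[\cX_{g_\cE},Z]$ is a combination of the $c_i$ with coefficients smooth in $\hp$. By \eqref{leibniz}, the derivatives of any given positive order therefore solve a linear system whose coefficients and sources involve only lower derivatives. Induction and Gr\"onwall's inequality bound all $Z^Ju$. The equation then bounds the time derivatives.
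\end{proof}

By \eqref{energy} and \eqref{dominated}, the proposition applies with $\beta=b$ to every dominated solution $\bar f$. We fix $\delta$ and $\zeta$ accordingly, and keep the name $\bar f$ for the extension to $\mathcal S$. For Theorem~\ref{thm:main} we take $\bar f=0$ and $\delta=1/2$.

\section{The regular conformal system}\label{sec:system}

This section derives a hyperbolic system which is satisfied by solutions of \eqref{EB} and contains no negative power of $\Omega$.

Let $(\tilde g,f)$ solve \eqref{EB} and let $g=\Omega^2\tilde g$. Denote by $\nabla$, $R$ and $L=\frac12(\operatorname{Ric}-\frac16Rg)$ the connection, scalar curvature and Schouten tensor of $g$. Set $s=\frac14\Box_g\Omega+\frac1{24}R\Omega$. Friedrich's equations \cite{F91,VK}, derived in the appendix, read
\begin{align}
\nabla_a\nabla_b\Omega&=-\Omega L_{ab}+sg_{ab}+\tfrac\kappa2\Omega^3T_{ab},\label{F1}\\
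\nabla_as&=-L_{ab}\nabla^b\Omega+\tfrac\kappa2\Omega^2T_{ab}\nabla^b\Omega,\label{F2}\\
2\nabla_{[c}L_{d]b}&=\nabla_a\Omega\,d^a{}_{bcd}+\Omega\,\mathcal J_{bcd},\label{F3}\\
\nabla_ad^a{}_{bcd}&=\mathcal J_{bcd},\label{F4}\\
g(\nabla\Omega,\nabla\Omega)&=2\Omega s,\label{F5}
\end{align}
where
\[
\mathcal J_{bcd}=\kappa\big(\Omega\nabla_{[c}T_{d]b}+3\nabla_{[c}\Omega\,T_{d]b}-g_{b[c}T_{d]e}\nabla^e\Omega\big).
\]
In addition,
\begin{equation}\label{Riem}
\operatorname{Riem}(g)=\Omega\,d+g*L.
\end{equation}

Fix a smooth reference metric $\bar g$ on $\mathcal S$ and impose the gauge
\begin{equation}\label{gauge}
R[g]=R[\bar g],\qquad
g^{\mu\nu}\big(\Gamma^\lambda_{\mu\nu}[g]-\Gamma^\lambda_{\mu\nu}[\bar g]\big)=0.
\end{equation}
Let $Y$ range over the fields $H_a$ and $V$. Our unknown is $U=(W,F)$, where
\begin{equation}\label{unknowns}
W=(g,g',\Omega,\Omega',s,L,d),\quad g'=cg,\quad\Omega'=c\Omega,\qquad
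F=(F_I)_{|I|\leq2},\quad F_I=Y^If.
\end{equation}
Write $m[F]$ for the array of moments $\int F_I\,p_ap_b\,dp/|p|$, and $Q(F,F)$ for the array of all $Q(F_I,F_{I'})$.

\begin{proposition}\label{prop:system}
In the gauge \eqref{gauge}, $U$ satisfies a system of the form
\begin{equation}\label{R}
\left\{
\begin{aligned}
g^{\mu\nu}c_\mu c_\nu W&=\mathcal N+\kappa\,\mathcal M\,m[F],\\
\cX_gF&=\mathcal A\,F+\mathcal B\,Q(F,F).
\end{aligned}
\right.
\end{equation}
The coefficients are smooth functions of $W$, $cW$ and the derivatives of $\bar g$ of order at most four, for all real values of $\Omega$. The coefficients $\mathcal A$ and $\mathcal B$ also depend smoothly on $\hp$. The equation for $F_\emptyset=f$ is \eqref{Bz}.
\end{proposition}

\begin{proof}
The Christoffel symbols are functions of $(g,g')$. For a tensor $S$ among the unknowns, $\Box_gS-g^{\mu\nu}c_\mu c_\nu S$ is therefore a function of $(W,cW)$.

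In the wave gauge, $\operatorname{Ric}(g)+\frac12g^{\mu\nu}c_\mu c_\nu g$ is a function of $g$, $g'$ and the $2$-jet of $\bar g$. Since $\operatorname{Ric}=2L+\frac16R[\bar g]g$, we obtain the equation for $g$. The definition of $s$ is the equation for $\Omega$. The right-hand sides of these two equations do not contain $cW$, so applying $c_\mu$ gives the equations for $g'$ and $\Omega'$. The divergence of \eqref{F2} is the equation for $s$.

Apply $\nabla^c$ to \eqref{F3}, commute derivatives, and use $\nabla^cL_{cb}=\frac16\nabla_bR$. This gives
\[
\Box_gL=\tfrac16\nabla\nabla R[\bar g]+\operatorname{Riem}*L+\nabla(\nabla\Omega*d)+\nabla*(\Omega\mathcal J).
\]
The left and right duals of a tensor with Weyl symmetries coincide. Hence \eqref{F4} is equivalent to $\nabla_{[e}d_{cd]ab}=(g*\mathcal J)_{ecdab}$. Applying $\nabla^e$ and using \eqref{F4} again yields
\[
\Box_gd=\operatorname{Riem}*d+\nabla*\mathcal J.
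\]
We substitute \eqref{Riem} for the curvature and write derivatives of $\Omega$ through $\Omega'$. The matter terms contain at most two derivatives of $T$. Parallel transport preserves $dp/|p|$, so that
\[
\nabla_aT_{bc}=\int H_af\,p_bp_c\frac{dp}{|p|},\qquad
\nabla_e\nabla_aT_{bc}=\int H_eH_af\,p_bp_c\frac{dp}{|p|}+\Gamma*\nabla T.
\]
All matter terms are thus linear in $m[F]$, which proves the first line of \eqref{R}.

The structure equations give
\[
[H_a,H_b]=\Gamma*H+\operatorname{Riem}*V,\qquad[H_a,V]=\Gamma*V.
\]
By \eqref{Riem}, these coefficients are functions of $W$ without derivatives. It follows that $[\cX_g,Y]=\mathsf a(W,\hp)\cdot Y$. Likewise, $Y\zeta(\Omega)$ and $|p|^{-1}Y|p|$ are functions of $(W,\hp)$. Applying one field $Y$ to \eqref{Bz} and using \eqref{leibniz} gives an equation for $Yf$ whose coefficients depend only on $(W,\hp)$. A second application differentiates these coefficients once. This proves the second line.
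\end{proof}

We fix one choice of the coefficients and regard \eqref{R} as a system for independent unknowns. A solution is called \emph{geometric} on an open set if, on that set, $\Omega>0$, the pair $(\Omega^{-2}g,F_\emptyset)$ solves \eqref{EB}, the gauge \eqref{gauge} holds, and the remaining components are given by their definitions.

The derivation used only \eqref{F1}--\eqref{gauge} and \eqref{Bz}. With $\kappa=0$ and $\bar g=g_\cE$, these hold on all of $\mathcal S$ for
\[
g=g_\cE,\qquad\Omega=\Omega_0,\qquad s=\tfrac12(\cos\tau-\cos\psi),\qquad d=0,\qquad f=\bar f.
\]
We denote the corresponding solution of \eqref{R} by $\bar U=(W_0,\bar F)$.

\section{Energy and a priori estimates}\label{sec:energy}

We now solve \eqref{R} near $\bar U$ on the whole slab. For a weight $\beta(\tau)$, set
\[
\|U(\tau)\|_n=\|W\|_{H^{n+1}(\Sp^3)}+\|\partial_\tau W\|_{H^n(\Sp^3)}+\|F\|_{n,\beta(\tau)}.
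\]
Divide the two equations by the coefficients of $\partial_\tau^2W$ and $\partial_\tau F$. The system takes the form $\mathcal P_UU=\mathcal G(U)$, where
\[
\mathcal P_U=\big(\partial_\tau^2+\mathsf b^{i\mu}(g)\,c_ic_\mu,\ \ \partial_\tau+\mathsf a(g,cg,\hp)\cdot Z\big).
\]
We measure right-hand sides in the norm $\|\cdot\|_{H^n}+\|\cdot\|_{n,\beta}$, denoted by $\|\cdot\|_n'$. Note that $|m[F]|\lesssim|F|_\beta$. By \eqref{product}, \eqref{algebra} and Moser's inequalities, $\mathcal G$ is Lipschitz from bounded sets of $\|\cdot\|_n$ to $\|\cdot\|_n'$ for $n\geq4$. For $n\geq6$,
\begin{equation}\label{tame}
\|\mathcal G(U)\|_n'\leq C(\|U\|_{n-1})\,(1+\|U\|_n).
\end{equation}
Here and below, $g$ stays in a compact set of the metrics allowed in Section~\ref{sec:spaces}.

\begin{lemma}\label{lem:linear}
Suppose that $\big|\mathsf a\cdot Z|p|\big|\leq\Lambda|p|$, and let $\beta(\tau)=\beta_0e^{-\Lambda\tau}$. If $\mathcal P_UU^\sharp=G$ and $n\geq4$, then
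\[
\|U^\sharp(\tau)\|_n\leq C\|U^\sharp(\tau_0)\|_n+C\int_{\tau_0}^\tau\|G\|_n'\,d\tau',
\]
where $C$ depends on $\sup\|U\|_n$. For $n\geq6$, the constant may be taken to depend only on $\sup\|U\|_{n-1}$, provided that $\|U\|_n\|U^\sharp\|_{n-1}$ is added to the integrand.
\end{lemma}

\begin{proof}
For the wave part this is the usual energy estimate. For the transport part, the choice of $\beta$ gives $(\partial_\tau+\mathsf a\cdot Z)(\beta|p|)\leq0$, and $\mathsf a\cdot Z$ has bounded divergence. Apply $Z^J$, multiply by $e^{2\beta|p|}Z^JF^\sharp$, and integrate. The derivative of the weight has a favourable sign, and \eqref{product} bounds the commutators. Gr\"onwall's inequality completes the proof.
\end{proof}

\begin{proposition}\label{prop:wp}
Statements (a) and (b) hold for every system of the form \eqref{R}.
\begin{enumerate}
\item[(a)] Smooth data on a slice give a smooth solution for a short time.
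\item[(b)] Two smooth solutions with the same Cauchy data on a piece of spacelike hypersurface agree in its future domain of dependence.
\item[(c)] Consider the system of Proposition~\ref{prop:system}, with $\beta(\tau)=\frac b2e^{-\tau}$. Let data at $\tau_0\in[0,\pi]$ have all norms $\|\cdot\|_n$ finite, and suppose that
\[
\|U(\tau_0)-\bar U(\tau_0)\|_5+\|\bar g-g_\cE\|_{C^{10}}+\kappa\sup_\tau\|\bar F\|_{5,\beta}\leq\eps.
\]
If $\eps$ is small, there is a smooth solution on $[\tau_0,\pi+\delta]$, and $\|U-\bar U\|_5\leq C\eps$. If $F_\emptyset\geq0$ initially, then $F_\emptyset\geq0$ for all time.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (c). Let $U^0=\bar U$, and solve $\mathcal P_{U^j}U^{j+1}=\mathcal G(U^j)$ with the given data. Since $\cX_{g_\cE}|p|=0$, Lemma~\ref{lem:linear} applies with $\Lambda=1$ as long as $\|U^j-\bar U\|_5$ is below a fixed small constant. We have
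\[
\mathcal P_{U^j}(U^{j+1}-\bar U)=\big(\mathcal G(U^j)-\mathcal G(\bar U)\big)+\big(\mathcal G(\bar U)-\mathcal P_{\bar U}\bar U\big)+(\mathcal P_{\bar U}-\mathcal P_{U^j})\bar U.
\]
The second term is $O(\eps)$, because $\bar U$ solves the system with $\kappa=0$ and $\bar g=g_\cE$. In the third term the extra derivative falls on $\bar U$, all of whose norms are finite by Proposition~\ref{prop:flat}. Therefore
\[
\|U^{j+1}-\bar U\|_5(\tau)\leq C\eps+C\int_{\tau_0}^\tau\|U^j-\bar U\|_5\,d\tau'.
\]
By induction, $\|U^j-\bar U\|_5\leq C\eps e^{C\tau}$, and the smallness assumption is maintained.

For the differences we use the norm of order four, in which $(\mathcal P_{U^j}-\mathcal P_{U^{j-1}})U^j$ is controlled by the bound just obtained. This gives
\[
\|U^{j+1}-U^j\|_4(\tau)\leq C\int_{\tau_0}^\tau\|U^j-U^{j-1}\|_4\,d\tau',
\]
so the iterates converge. For $n\geq6$, Lemma~\ref{lem:linear}, \eqref{tame} and induction on $n$ give
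\[
\|U^{j+1}\|_n(\tau)\leq C_n+C_n\int_{\tau_0}^\tau\|U^j\|_n\,d\tau'.
\]
All norms are thus bounded uniformly in $j$, and the limit is smooth.

Write $F_\emptyset=f_+-f_-$ with $f_\pm\geq0$. By \eqref{Bz},
\[
\cX_gf_-\leq\zeta(\Omega)\big(Q^+(f_+,f_-)+Q^+(f_-,f_+)\big)+Cf_-.
\]
The weighted $L^2$ estimate and \eqref{bilinear} show that $f_-$ remains zero. This proves (c).

For (a), use the same iteration on a short interval, with $\Lambda$ large.

For (b), estimate the difference of the two solutions in $\|\cdot\|_0$ over a lens-shaped region with spacelike boundary, again with $\Lambda$ large. The bound \eqref{bilinear} is pointwise in spacetime. The fluxes through the future boundary have a favourable sign, since the characteristics of $\cX_g$ are null. Gr\"onwall's inequality shows that the difference vanishes.
\end{proof}

\section{Global existence and completeness}\label{sec:global}

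It remains to show that the solution of \eqref{R} describes the physical spacetime, and to identify its boundary. We treat both theorems at once. In either case, $\mathscr G+[f_0-\bar f_0]_{15}+\kappa\sup_\tau\|\bar F\|_{5,\beta}\lesssim\eps$.

\subsection{Recovery of the Einstein--Boltzmann system}

\begin{lemma}\label{lem:local}
Smooth data for \eqref{EB} have a local future development, which is locally unique up to isometry.

Suppose, in addition, that $S\subset\mathcal S$ is a hypersurface on which $f$ and the $1$-jets of $g$ and $\Omega>0$ are prescribed. Assume that $S$ is spacelike, that the wave gauge condition holds on $S$, and that $(\Omega^{-2}g,f)$ induces data satisfying the constraints. Then near each point of $S$ there is a geometric solution of \eqref{R} on the future side with these values. Its jets on $S$ are determined by the prescribed ones.
\end{lemma}

\begin{proof}
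Identify a small piece of the initial manifold with a subset of $\Sp^3$, and extend the data arbitrarily. In the wave gauge relative to $g_\cE$, the system \eqref{EB} has the form \eqref{R} with $W=\tilde g$ and $F=f$. Proposition~\ref{prop:wp}(a) provides a solution. Collisions conserve energy and momentum, so $\tilde T$ is divergence free. As in vacuum \cite{CB}, the gauge vector then solves a homogeneous wave equation with zero data, and it vanishes. Uniqueness follows by putting two developments in this gauge and applying Proposition~\ref{prop:wp}(b).

For the second assertion, let $(\tilde g,f)$ be a local development of the induced data. Its scalar curvature is zero. We look for a function $\Omega$ and a map $\Psi$ into $\cE$ such that
\[
\Box_{\tilde g}\Omega=-\tfrac16\Omega^3\,R[\bar g]\circ\Psi,\qquad
\Psi\text{ is a wave map from }\Omega^2\tilde g\text{ to }\bar g.
\]
This is a semilinear wave system. On $S$ we prescribe the given $1$-jet of $\Omega$, take $\Psi$ to be the identity, and require $d\Psi$ to match the unit normals. Then $\Psi$ is a local diffeomorphism, and $\Psi_*(\Omega^2\tilde g)$ satisfies \eqref{gauge}. This metric has the prescribed $1$-jet on $S$, because the transversal derivative of a metric is fixed by the second fundamental form and the wave gauge condition.

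Finally, \eqref{F5} and the trace of \eqref{F1} express the second transversal derivative of $\Omega$ through the prescribed quantities. Then \eqref{F1} gives $L$, the wave gauge gives the second transversal derivative of $g$, and \eqref{Bz} gives the first transversal derivative of $f$. Differentiating these relations determines all higher jets.
\end{proof}

Cauchy data for \eqref{R} obtained in this way will also be called geometric.

\begin{proposition}\label{prop:geometric}
Let $U$ be a smooth solution of \eqref{R} on $[\tau_0,\pi+\delta]\times\Sp^3$, with geometric data on an open set $O\subset\{\tau=\tau_0\}$. Then $U$ is geometric on
\[
D(O)=\big\{z:\ \tau(z)<\pi+\delta,\quad\Omega>0\text{ on }J^-(z),\quad J^-(z)\cap\{\tau=\tau_0\}\subset O\big\}.
\]
\end{proposition}

\begin{proof}
We use the touching argument of \cite{CBG}; see also \cite{Sbi}. The set $D(O)$ is relatively open and contains the past of each of its points. Let $\mathcal Z\subset D(O)$ consist of the points near which $U$ is not geometric. It is closed in $D(O)$. By Lemma~\ref{lem:local} and Proposition~\ref{prop:wp}(b), it does not meet $O$.

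Suppose that $z\in\mathcal Z$, and let $y_0$ minimize $\tau$ on the compact set $\mathcal Z\cap J^-(z)$. Then $\mathcal Z\cap J^-(y_0)=\{y_0\}$. If $z'\in I^+(y_0)$ is close to $y_0$, the compact set $\mathcal Z\cap J^-(z')$ lies in a convex normal neighbourhood of $y_0$. Let $y$ maximize the Lorentzian distance to $z'$ on this set. The level set $S$ of the distance through $y$ is smooth and spacelike, and $U$ is geometric just to its past.

By continuity, the relations used in Lemma~\ref{lem:local} hold on $S$ near $y$, together with all their derivatives. Hence the data of $U$ on $S$ are geometric. Lemma~\ref{lem:local} and uniqueness show that $U$ is geometric on the future side as well. This contradicts $y\in\mathcal Z$.
\end{proof}

\subsection{Construction of the development}
The Kerr metric is not conformally smooth at spatial infinity, so we proceed in two time steps. Put
\[
\tau_1=\frac\pi{16},\qquad
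\mathcal K=\Big\{0\leq\tau\leq\tau_1,\ \ \frac\pi2\leq\psi\leq\frac{7\pi}8+\tau\Big\}.
\]
The unit ball in $\{t=0\}$ corresponds to $\psi\leq\pi/2$. The compact set $\mathcal K$ lies in $|x|\geq1$ and meets null infinity only at $\tau=\tau_1$, $\psi=15\pi/16$.

By Lemma~\ref{lem:Kerr}, $\Omega_0^2\hat g$ is smooth and $O(\eps)$-close to $g_\cE$ near $\mathcal K$. Using a fixed cutoff, choose $\bar g$ equal to $\Omega_0^2\hat g$ near $\mathcal K$, with $\|\bar g-g_\cE\|_{C^{10}}\lesssim\eps$. Near $\mathcal K$, the triple $(g,\Omega,f)=(\bar g,\Omega_0,0)$ satisfies \eqref{gauge}. It defines a geometric solution $\hat U$ where $\Omega_0>0$. By the same lemma, $\hat U$ extends smoothly across null infinity, and its wave part is $O(\eps)$-close to $W_0$ in $C^7$.

\medskip
\noindent\textit{From the Cauchy slice to a hyperboloid.}
At $\tau=0$, give $\Omega$ the $1$-jet of $\Omega_0$, and give $g$ the lapse and shift of $\bar g$. The data $(h,k)$ and the wave gauge condition determine the $1$-jet of $g$. Together with $f_0$, this defines geometric data for $\psi<\pi$, which equal those of $\hat U$ for $\pi/2\leq\psi\leq7\pi/8$.

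Near $\{\psi\leq7\pi/8\}$ the factor $\Omega_0$ is bounded below, and the recursion in Lemma~\ref{lem:local} uses fewer than fifteen derivatives. The data are therefore $O(\eps)$-close to $\bar U(0)$ in $\|\cdot\|_5$ there. For the kinetic part, we use that $\Omega_0\geq1$ on the support of $f_0$, and that $\beta(0)=b/2$ leaves room for the $O(\eps)$ change of frame. Cut the data off to $\bar U(0)$ just beyond $\psi=7\pi/8$. Proposition~\ref{prop:wp}(c) gives a solution $U^{(1)}$.

For small $\eps$, causal curves satisfy $|d\psi/d\tau|\leq3/2$. By Proposition~\ref{prop:geometric}, $U^{(1)}$ is geometric near $\{\tau\leq\tau_1,\ \psi\leq3\pi/4\}$. By Proposition~\ref{prop:wp}(b), it equals $\hat U$ on $\{\tau\leq\tau_1,\ 5\pi/8\leq\psi\leq3\pi/4\}$. We thus obtain a solution of \eqref{EB} on the strip $D_0\cap\{\tau\leq\tau_1\}$, given by $U^{(1)}$ for $\psi\leq3\pi/4$ and by $\hat g$ for $\psi\geq5\pi/8$.

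\medskip
\noindent\textit{From the hyperboloid to infinity.}
At $\tau=\tau_1$, take the data of $U^{(1)}$ for $\psi\leq3\pi/4$ and those of $\hat U$ for $5\pi/8\leq\psi\leq15\pi/16$. Cut them off to $\bar U(\tau_1)$ just beyond $\psi=15\pi/16$, keeping $\Omega=\Omega_0$ there. These data are $O(\eps)$-close to $\bar U(\tau_1)$. They are geometric on
\[
\mathcal H=\{\tau=\tau_1,\ \psi<15\pi/16\}=\{\tau=\tau_1,\ \Omega>0\}.
\]
Proposition~\ref{prop:wp}(c) gives a solution $U$ on $[\tau_1,\pi+\delta]\times\Sp^3$, with $\|U-\bar U\|_5\lesssim\eps$ and $f\geq0$. It is geometric on $D=D(\mathcal H)$ and joins smoothly to the solution on the strip. The union of the strip and $D$ is the spacetime that we shall study.

\subsection{The conformal boundary}
By the energy bound and the wave equation, $\Omega$ is $O(\eps)$-close to $\Omega_0$ in $C^2$. Every point with $\tau\geq\pi+\delta/2$ has in its past a point with $\tau=\pi$ and $\psi\geq\delta/4$. There $\Omega_0\leq-c\delta^2$, so $\Omega<0$ for small $\eps$. Thus $\overline D$ does not meet the top of the slab. Put $\partial^+D=\overline D\setminus D$.

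\begin{lemma}\label{lem:boundary}
We have $\Omega=0$ on $\partial^+D$. There is a nondegenerate critical point $i^+\in\partial^+D$ of $\Omega$ such that $\partial^+D\setminus\{i^+\}$ is a smooth null hypersurface. On this hypersurface $d\Omega\neq0$, and its generators end at $i^+$.
\end{lemma}

\begin{proof}
Equations \eqref{F1} and \eqref{F5} hold on $\overline D$ by continuity. Along an affinely parametrized null geodesic in $\overline D$, equation \eqref{F1} gives
\begin{equation}\label{ode}
\ddot\Omega=\big(-L_{ab}+\tfrac\kappa2\Omega^2T_{ab}\big)\dot z^a\dot z^b\,\Omega.
\end{equation}
If $z\in\overline D$, then $I^-(z)\subset D$ and $J^-(z)\subset\overline D$.

Let $y\in\overline D$ be a zero of $\Omega$. We claim that $d\Omega(v)\leq0$ for every future causal vector $v$ at $y$. If $\tau(y)>\tau_1$, this holds because $\Omega>0$ on $I^-(y)$. If $\tau(y)=\tau_1$, it holds because $d\Omega$ is null by \eqref{F5} and $\partial_\tau\Omega=-\sin\tau_1<0$.

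Now take $z\in\partial^+D$. Since $z\notin D$, there is a zero $y$ of $\Omega$ in $J^-(z)$, and $y\notin I^-(z)$. Either $y=z$, or a null geodesic in $\overline D$ runs from $y$ to $z$. Along this geodesic $\Omega\geq0$, while $\Omega(y)=0$ and $\dot\Omega(y)\leq0$. Hence $\dot\Omega(y)=0$, and \eqref{ode} gives $\Omega(z)=0$.

In the slab $\tau_1\leq\tau\leq\pi+\delta$, the only critical zero of $\Omega_0$ is $(\tau,\psi)=(\pi,0)$, where the Hessian is $-g_\cE$. Therefore $\Omega$ has at most one critical zero, and any such zero is nondegenerate. Near any other point of $\partial^+D$, the set $\{\Omega>0\}$ is connected, meets $D$, and avoids $\partial^+D$. It therefore coincides with $D$ there. So $\partial^+D$ is locally the smooth hypersurface $\{\Omega=0\}$, which is null by \eqref{F5}.

The field $\nabla\Omega$ is tangent to this hypersurface and future directed. Along its integral curves, $\tau$ increases and remains bounded. Since $\partial^+D$ is compact, these curves accumulate only at critical zeros of $\Omega$. Such a zero $i^+$ therefore exists, and all the curves converge to it.
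\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and of the first part of Theorem~\ref{thm:large}]
Let $\scri$ be the union of $\partial^+D\setminus\{i^+\}$ and the null infinity of the Kerr part of the strip. The smooth extensions in (ii) and (iii), the bound \eqref{close} and the inequality $f\geq0$ follow from Proposition~\ref{prop:wp}(c) and Lemmas~\ref{lem:boundary} and~\ref{lem:Kerr}.

For $|x|\geq3$ the causal cones of $\hat g$ lie inside those of $\eta$, because $M\geq0$. Every past inextendible causal curve in $D$ meets $\mathcal H$, and every such curve in the strip meets $\{t=0\}$. Thus our spacetime is a globally hyperbolic future development of the data. We next prove completeness.

A future inextendible causal geodesic which never leaves the strip satisfies $t\to\infty$ and $|x|\to\infty$ in the Kerr region. Its conserved energy is eventually comparable to $\dot t$, so it is complete. If it is null, it ends on the null infinity of Kerr.

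A null geodesic which enters $D$ reaches $\partial^+D$ at a finite value of its $g$-affine parameter $\lambda$. At that point $\Omega=0$, and $\dot\Omega\neq0$ by \eqref{ode}. The endpoint therefore lies on $\scri$. The physical affine parameter $\int\Omega^{-2}\,d\lambda$ diverges.

Consider finally a timelike geodesic in $D$, with proper time $\lambda$ and momentum covector $\xi$. It is a trajectory of the Hamiltonian $\frac12\Omega^2g^{\mu\nu}\xi_\mu\xi_\nu$ at the level $-\frac12$. Put $\mathsf e=-\xi(\partial_\tau)$. Since $g$ is close to $g_\cE$,
\[
|\xi_\mu|+\Omega^{-1}\lesssim\mathsf e,\qquad\Omega^2\mathsf e\lesssim\frac{d\tau}{d\lambda}.
\]
Hamilton's equations give
\[
\Big|\frac{d\mathsf e}{d\lambda}\Big|
=\Big|\tfrac12\Omega^2(\partial_\tau g^{\mu\nu})\xi_\mu\xi_\nu-\Omega^{-1}\partial_\tau\Omega\Big|
\lesssim\Big(\frac{d\tau}{d\lambda}+1\Big)\mathsf e.
\]
As $\tau$ is bounded, $\mathsf e$ grows at most exponentially in $\lambda$. On a bounded interval of proper time, $\xi$ and $\Omega^{-1}$ are therefore bounded. The geodesic stays in a compact subset of $T^*D$ and can be continued. This proves completeness.

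By Lemma~\ref{lem:local} and the argument of Choquet-Bruhat and Geroch \cite{CBG}, the data have a unique maximal future development. A future complete development admits no proper extension to the future, so ours is the maximal one.
\end{proof}

\subsection{Initial data and opaque clouds}\label{sec:examples}
We first construct admissible data. Let $u_0\geq0$ be supported in $|x|\leq1/2$, with all norms $[u_0]_N$ finite when $b$ is replaced by $2b$. Assume that $\int u_0\,p\,dp=0$ and that $\rho=\int u_0|p|\,dp$ is a radial function of $x$. No other symmetry is required. Set
\[
\phi=1+\tfrac\kappa4(-\Delta)^{-1}\rho,\qquad
h_{ij}=\phi^4\delta_{ij},\qquad k=0,\qquad
f_0(x,p)=\phi^{-5}u_0(x,\phi^{-2}p).
\]
The momentum density vanishes, and the energy density is $\phi^{-5}\rho$. Since $R(h)=-8\phi^{-5}\Delta\phi=2\kappa\phi^{-5}\rho$, the constraints hold.

For $|x|>1/2$ these data are a static Schwarzschild slice, of mass $M=\frac\kappa{8\pi}\int\rho\,dx$. Suppose that $M$ is small. Choose $\Phi=\mathrm{id}+O(M)$ to agree, near $\{t=0,\ |x|=1\}$, with the change from static isotropic coordinates to Kerr--Schild coordinates. For $|x|\geq1$, replace the data by those induced by $\Phi^*\tilde g_{M,0}$. The result is admissible.

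If $u_0$ is small, these data satisfy the hypothesis of Theorem~\ref{thm:main}. For a fixed $u_0$ of any size, they satisfy
\begin{equation}\label{kappa}
\mathscr G+[f_0-u_0]_{15}=O(\kappa).
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{thm:large}]
For every $A>0$, the function $Ae^{-2|p|}$ solves \eqref{Bz} on the cylinder, since both sides vanish. Choose $\delta$ as in Proposition~\ref{prop:flat}, with this $A$ and with $\beta=1$. Let $0\leq\chi(\psi)\leq1$ be smooth, equal to $1$ for $\psi\leq\pi-\delta$ and to $0$ near $\psi=\pi$.

In $\{\tau+\psi<\pi-\delta\}$, the solution with datum $A\chi e^{-2|p|}$ equals $Ae^{-2|p|}$. By Proposition~\ref{prop:flat} it extends to $\mathcal S$. By \eqref{energy}, its restriction to $D_0$ is a global solution $u$ on Minkowski space such that, in physical variables,
\[
u(0,x,p)=A\chi\,e^{-|p|\langle x\rangle^2},\qquad
|u|\leq2A\exp\big(-\tfrac12|p|\langle x-t\hp\rangle^2\big).
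\]
The datum has compact support in $x$, and its optical depth is at least $cA$ for an absolute constant $c>0$.

For $r\geq1$, the function $\bar f(t,x,p)=r\,u(rt,rx,p)$ is again a solution, with the same optical depth. It is dominated with $b=1/4$ once $r$ is so large that $\bar f_0$ is supported in $|x|\leq1/2$. The construction above applies with $u_0=\bar f_0$, and \eqref{kappa} gives the required data for all small $\kappa$.
\end{proof}

\appendix
\section{Collision identities and conformal tools}

We record the covariance properties of the collision operator, derive the conformal equations, and describe the Kerr metric at null infinity.

\subsection{The collision operator}
The centre-of-momentum form of $Q$ is equivalent to
\begin{equation}\label{covariant}
|p|\,Q(u,w)=\frac12\int\fs\,\sigma_0(\theta)\,\delta^{(4)}(p+q-p'-q')\big[u(p')w(q')-u(p)w(q)\big]\frac{dq}{|q|}\frac{dp'}{|p'|}\frac{dq'}{|q'|};
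\end{equation}
see \cite{CeK,STV}. This formula shows that $|p|Q$ is Lorentz invariant. It also shows that $B\,dp\,dq\,d\omega$ is invariant under the exchange of incoming and outgoing momenta, and that $\int Q(f,f)\,p_a\,dp=0$.

If $g=\Omega^2\tilde g$, the frame components of a covector satisfy $\tilde p=\Omega p$. The kernel \eqref{kernel} is homogeneous of degree zero, so $\tilde Q=\Omega^3Q$. The geodesic Hamiltonians differ by the factor $\Omega^2$, so $\tilde X=\Omega^2X$ on null covectors. Therefore
\begin{equation}\label{confB}
\cX_gf=\Omega^2Q(f,f),\qquad\tilde T=\Omega^2T,
\end{equation}
where $T$ is the energy--momentum tensor of $f$ computed with $g$, and both tensors carry lower indices.

\subsection{The conformal equations}
The Schouten tensors are related by
\[
\tilde L=L+\Omega^{-1}\nabla\nabla\Omega-\tfrac12\Omega^{-2}g(\nabla\Omega,\nabla\Omega)\,g.
\]
By \eqref{EB} and \eqref{confB}, $\tilde L=\frac\kappa2\Omega^2T$. The trace gives \eqref{F5}, and the full identity then gives \eqref{F1}. Differentiating \eqref{F5} and using \eqref{F1} gives \eqref{F2}.

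The contracted Bianchi identity is $\nabla_aC^a{}_{bcd}=2\nabla_{[c}L_{d]b}$, and
\[
\nabla_a(\Omega^{-1}C^a{}_{bcd})=\Omega^{-1}\tilde\nabla_aC^a{}_{bcd}=2\Omega^{-1}\tilde\nabla_{[c}\tilde L_{d]b}.
\]
With $\Upsilon=\nabla\log\Omega$, every symmetric tensor $S$ satisfies
\[
\tilde\nabla_{[c}S_{d]b}=\nabla_{[c}S_{d]b}+\Upsilon_{[c}S_{d]b}-g_{b[c}S_{d]e}\Upsilon^e.
\]
Taking $S=\tilde L$ gives \eqref{F4}. Substituting $C=\Omega d$ into the Bianchi identity for $g$ gives \eqref{F3}.

\subsection{The Kerr metric at null infinity}
Define $\varrho>0$ by $\frac{x_1^2+x_2^2}{\varrho^2+a^2}+\frac{x_3^2}{\varrho^2}=1$. The outgoing Kerr--Schild form is
\begin{equation}\label{Kerr}
\begin{gathered}
\tilde g_{M,a}=\eta+\frac{2M\varrho^3}{\varrho^4+a^2x_3^2}\,\ell\otimes\ell,\\
\ell=dt-\frac{(\varrho x_1-ax_2)\,dx_1+(\varrho x_2+ax_1)\,dx_2}{\varrho^2+a^2}-\frac{x_3\,dx_3}{\varrho}.
\end{gathered}
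\end{equation}

\begin{lemma}\label{lem:Kerr}
For $|a|\leq1/2$ and small $M$, the metric $\Omega_0^2\tilde g_{M,a}$ and its rescaled Weyl tensor extend smoothly across $\{\tau+\psi=\pi,\ 0<\psi<\pi\}$. Near any compact part of this set or of $\{|x|\geq3/4\}$, they differ from $g_\cE$ and $0$, respectively, by $O(M)$ in every $C^n$.
\end{lemma}

\begin{proof}
Let $r=|x|$ and $u=t-r$. Near null infinity, $u=\tan\frac{\tau-\psi}2$, $1/r=\Omega_0/\sin\psi$ and $x/r$ are smooth coordinates on $\cE$. The quotient $\varrho/r$ is a smooth function of $r^{-2}$ and $x/r$, equal to $1$ at $r=\infty$.

In these coordinates, $\ell$ is the sum of $du-r^2(1-\varrho/r)\,d(1/r)$ and an angular form with smooth coefficients. The factor multiplying $\ell\otimes\ell$ in \eqref{Kerr} is $M/r$ times a smooth function. This proves the assertion for the metric.

The Weyl tensor of a vacuum metric vanishes on a smooth null infinity with spherical cross sections \cite{Pen,VK}. Here it is smooth and $O(M)$, so the same is true after division by the defining function $\Omega_0$.
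\end{proof}

\end{document}
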